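\documentclass[a4paper,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsp}{\mathfrak{sp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Harmonic measure of quarter-pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

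\begin{document}
\maketitle

\begin{abstract}
We compare the harmonic measure at infinity of a closed negatively curved manifold with its visibility and Patterson--Sullivan measures. When the curvature is strictly $1/4$-pinched and not constant, the harmonic measure is singular with respect to both. For these manifolds, this proves in every dimension Sullivan's conjecture and its counterpart for the measure of maximal entropy.
\end{abstract}

\section{Introduction}

The sphere at infinity of a closed negatively curved manifold carries three natural classes of measures. Two of them are defined by geodesics and the third by Brownian motion. They coincide for locally symmetric spaces, and the problem is to decide whether two of them can coincide elsewhere. We study the two comparisons which involve Brownian motion.

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of negative curvature and dimension $d+1$. Let $X$ be its universal cover, $\Gamma$ its fundamental group and $o\in X$ a base point. The \emph{visibility measure} $\lambda$ on $\partial X$ is the image of the round measure on the unit sphere of $T_oX$ by the endpoint map. The \emph{Patterson--Sullivan measure} $\mu=\mu_o$ belongs to the equivariant family $(\mu_x)$ such that
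\[
\frac{d\mu_x}{d\mu_o}(\eta)=e^{-h\,b_\eta(x)},
\]
where $h$ is the volume entropy and $b_\eta$ the Busemann function vanishing at $o$. The \emph{harmonic measure} $\nu_x$ is the law of the limit point of Brownian motion started at $x$, and we put $\nu=\nu_o$. The three classes do not depend on $o$ and are ergodic under $\Gamma$. Any two of them are therefore equivalent or mutually singular.

Sullivan's conjecture \cite{Sul83} says that $\nu$ is equivalent to $\lambda$ only if $M$ is locally symmetric. The same is conjectured for $\nu$ and $\mu$, see \cite{Led90,Yue94}, and the statement for $\lambda$ and $\mu$ is Katok's entropy conjecture. For surfaces, all three were proved by A.~Katok \cite{Kat82,Kat88} and F.~Ledrappier \cite{Led90}. In higher dimension, T.~Humbert \cite{Hum24} proved Katok's conjecture near real and complex hyperbolic metrics, and a proof in general is given in the recent preprint \cite{OAI26}. These statements do not involve $\nu$, and we do not use them.

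For the harmonic measure in dimension at least three, the published rigidity results known to us assume much more than equivalence. For instance, if $\nu_x=\mu_x$ at every point, then horospheres have constant mean curvature and $M$ is locally symmetric \cite{Led90,FL92,BFL92,BCG95}. We need only the equivalence of the classes, under a hypothesis on the curvature. We say that $M$ is \emph{strictly $1/4$-pinched} if, after rescaling, its sectional curvatures lie in $[-b^2,-1]$ with $b<2$.

\begin{theorem}\label{th-main}
Let $M$ be a closed, strictly $1/4$-pinched, negatively curved manifold of dimension at least $3$. If the curvature of $M$ is not constant, then the harmonic measure is singular with respect to the visibility measure and with respect to the Patterson--Sullivan measure.
\end{theorem}

The manifold is not assumed to carry a hyperbolic metric. On the pinched manifolds of Gromov and Thurston \cite{GT87}, for example, the conclusion holds for every strictly $1/4$-pinched metric.

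Let $\beta$ be the stochastic entropy and $\ell$ the linear drift of Brownian motion on $X$. One has $\beta\le \ell h$, with equality if and only if $\nu$ and $\mu$ are equivalent \cite{Led88,Led90}. We thus obtain the equality case.

\begin{corollary}
For a closed, strictly $1/4$-pinched, negatively curved manifold of dimension at least $3$, one has $\beta=\ell h$ if and only if the curvature is constant.
\end{corollary}

Our starting point is the argument by which O.~Glorieux \cite[\S3.2]{Glo15} compares an embedded surface with the ambient quasi-Fuchsian manifold. If two boundary measures are equivalent, ergodicity makes their invariant currents proportional, and their two kernels on pairs of boundary points agree up to continuous functions of one variable. He evaluates this identity on four points pushed along an axis and recovers the length spectrum. We evaluate it on $2N$ points pushed along a typical geodesic, take a determinant, and let $N$ grow.

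The kernel attached to $\nu$ is the \emph{Na\"im kernel}
\[
\Theta(\xi,\eta)=\lim_{x\to\xi,\ y\to\eta}\frac{G(x,y)}{G(x,o)G(o,y)},
\]
where $G$ is the Green function of $X$. Its determinants are always very small. We write $(\cdot|\cdot)$ for the Gromov product at $o$.

\begin{theorem}\label{th-upper}
Suppose that the curvature of $M$ lies in $[-b^2,-1]$, and let $D>\max(d,bd-1)$. Let $\gamma$ be a geodesic with $\gamma(0)=o$. There are $c,C>0$ and a neighbourhood $O\subset\partial X$ of $\gamma(-\infty)$ such that, for all large $N$ and $L$,
\[
\big|\det\big(\Theta(\xi_i,\eta_j)\big)_{1\le i,j\le N}\big|\le C_N\exp\big(LN(C-cN^{1/D})\big)
\]
whenever $\xi_i\in O$ and $(\eta_j|\gamma(+\infty))\ge L$. The constant $C_N$ does not depend on $L$ or on the points.
\end{theorem}

The kernels attached to $\lambda$ and $\mu$ depend on the stable bundle of the geodesic flow, and two cases occur. In the \emph{algebraic case}, the slope of this bundle satisfies a polynomial equation with smooth coefficients along typical unstable leaves (Definition~\ref{def-alg}). This alone is rigid.

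\begin{theorem}\label{th-alg}
Let $M$ be closed and strictly $1/4$-pinched, of dimension at least $3$. In the algebraic case, $M$ has constant curvature.
\end{theorem}

In the \emph{transcendental case} there is no such equation. We then show that the two kernels cannot satisfy the bound of Theorem~\ref{th-upper} with $D<2d-1$, whereas the pinching allows such a $D$.

Several of our tools come from earlier work. Lemma~\ref{lem-finite} is a linear version of non-stationary normal forms \cite{KS17}. The use of the stable bundle along unstable leaves, modulo smooth functions, is inspired by the templates of M.~Tsujii and Z.~Zhang \cite{TZ23}. Invariant connections and the vanishing of tensors of order three go back to M.~Kanai \cite{Kan88} and to R.~Feres and A.~Katok \cite{FK89}. Lemma~\ref{lem-sub} is a variant of arguments of P.~Foulon \cite{Fou94} and C.~Butler \cite{But18}. The trace estimate behind Theorem~\ref{th-upper} adapts the method of P.~Li \cite{Li97} for harmonic functions of polynomial growth, see also \cite{CM98}. Let us finally mention that the parallel singularity problem for finitely supported random walks was recently solved for cocompact Fuchsian and Kleinian groups \cite{Ben26,KT26,Bog26}.

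\section{Algebraic case}

This section proves Theorem~\ref{th-alg}, and Brownian motion plays no role in it. The equations satisfied by the stable bundle are a priori smooth only along unstable leaves. The main step, Proposition~\ref{prop-transverse}, shows that they are also smooth transversally, in a measure-theoretic sense. They then define an invariant geometric structure, and each possible structure forces the stable bundle to be smooth.

\subsection{The space of geodesics}

Let $(\cG,\omega)$ be the symplectic manifold of oriented geodesics of $X$. It has dimension $2d\ge4$, and $\Gamma$ acts ergodically for its volume. We write its points $z=(\xi,\eta)$. The stable leaves $\{\eta=\mathrm{const}\}$ and the unstable leaves $\{\xi=\mathrm{const}\}$ are smooth Lagrangian submanifolds, with tangent bundles $E^s$ and $E^u$. Reversing the geodesics exchanges them, so each statement below has a symmetric one. If $c_1,c_2$ are disjoint arcs of $\partial X$, from $\xi$ to $\xi'$ and from $\eta$ to $\eta'$, then \cite{Ota92}
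\begin{equation}\label{eq-area}
\int_{c_1\times c_2}\omega=\pm2\big[(\xi|\eta)+(\xi'|\eta')-(\xi|\eta')-(\xi'|\eta)\big].
\end{equation}

We identify $\Gamma$-invariant objects on $\cG$ with objects on the unit tangent bundle $SM$ which are invariant under the geodesic flow $\phi_t$. The pinching has three consequences.
\begin{itemize}
\item[(P1)] The bundles $E^s$ and $E^u$ are $C^1$ \cite{HP75}. Hence $\partial X$ is a $C^1$ manifold whose Lebesgue class is that of $\lambda$, and $E^s_z=T_\xi\partial X$, $E^u_z=T_\eta\partial X$.
\item[(P2)] Up to a multiplicative constant, $\phi_t$ expands $E^u$ and contracts $E^s$ by factors between $e^t$ and $e^{bt}$.
\item[(P3)] An invariant measurable section of an invariant subquotient of $(T\cG)^{\otimes3}$ vanishes almost everywhere.
\end{itemize}
For (P3), note that the Lyapunov exponents of such a bundle have the form $\pm\chi\pm\chi'\pm\chi''$ with $\chi,\chi',\chi''\in[1,b]$, and are thus nonzero. A nonzero invariant section has exponent zero by recurrence.

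To each unit vector $v$ of $X$, with geodesic $z$, we attach a Darboux chart $(x,y)$ of $\cG$ centred at $z$ and defined on a fixed product of balls of $\R^d$. We require the unstable leaf of $z$ to be $\{y=0\}$ and its stable leaf to be $\{x=0\}$. The charts are chosen equivariant, measurable in $v$, and uniformly bounded in $C^\infty$, together with their inverses, when read on transversals to the flow at $v$. The leaves passing near the origin are graphs across the chart, with uniform $C^\infty$ bounds.

Fix a large $T$. By \emph{chart $n$} we mean the chart of $\phi_{nT}v$, for $n\in\mathbb Z$. Let $U_n$ and $S_n$ be its unstable and stable axes, so that $U_{n+1}\subset U_n$ and $S_n\subset S_{n+1}$. We usually omit $v$ and speak of almost every, or \emph{typical}, $z$. In chart $0$, the stable leaf through $(s,0)$ and the unstable leaf through $(0,t)$ are graphs $x=f_s(y)$ and $y=g_t(x)$. Their slopes
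\[
A(s)=Df_s(0),\qquad B(t)=Dg_t(0)
\]
are symmetric matrices which vanish at the origin.

\begin{definition}\label{def-alg}
The stable bundle is \emph{algebraic at $z$} if there is a polynomial $p(s,\cdot)$ on symmetric matrices, whose coefficients are smooth functions of $s$, such that $p(0,\cdot)\ne0$ and $p(s,A(s))=0$ for all small $s$.
\end{definition}

A change of chart acts on $A$ by an affine map depending smoothly on $s$, so the definition is intrinsic. By ergodicity the property holds almost everywhere or almost nowhere. These are the \emph{algebraic} and the \emph{transcendental} case. Here and below, the sets involved are obtained from Borel sets by projections along Polish spaces and countable operations, so they are Lebesgue measurable.

\subsection{Sections along unstable leaves}

A \emph{bundle} will be an equivariant vector bundle $\cE$ on $\cG$ which is smooth along unstable leaves, and trivialised over the unstable axes of the charts with transitions uniformly bounded in $C^\infty$. Equivariant bundles which are smooth on all of $\cG$ are examples. We write $\|\sigma\|_{j,n}$ for the $C^j$ norm of a section over $U_n$, read in chart $n$.

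The sign $\lesssim$ hides a factor which depends neither on $n$ nor on the section being estimated. The positive constants $c,C$ in exponents may change from line to line, but \emph{they never depend on the number of derivatives}. Our basic estimate is the following. If the derivatives of $\sigma$ of order less than $k$ vanish at $z$, with $0\le k\le j$, then
\begin{equation}\label{eq-basic}
\|\sigma\|_{j,0}\lesssim e^{(C-ck)n}\|\sigma\|_{j,-n}\qquad(n\ge0).
\end{equation}
Indeed, the map from chart $0$ to chart $-n$ is, on the leaf, a composition of $n$ uniformly smooth contractions, so each of its derivatives is $\lesssim e^{-cn}$. The change of trivialisation is a product of $n$ uniformly smooth matrices. Its derivatives of order $j$ are sums of at most $n^j$ products in which at most $j$ factors are differentiated, so they are $\lesssim e^{Cn}$. The chain rule and Taylor's formula give \eqref{eq-basic}. For $k=0$, the same estimate holds along any unstable leaf crossing the charts concerned.

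\begin{lemma}\label{lem-limit}
Let $\sigma_n$ be smooth functions on a ball, with $\|\sigma-\sigma_n\|_{C^0}\lesssim e^{-cn}$ and $\|\sigma_n\|_{C^j}\lesssim e^{Cn}$ for every $j$. Then $\sigma$ is smooth, with bounds depending only on these estimates.
\end{lemma}

\begin{proof}
By interpolation, $\|\sigma_{n+1}-\sigma_n\|_{C^k}\lesssim e^{-cn(1-k/j)+Cnk/j}$. This is summable when $j$ is large.
\end{proof}

The next lemma says that the sections which come from a much larger disc essentially form a finite-dimensional space.

\begin{lemma}\label{lem-finite}
Let $W>0$. For almost every $z$ there is a finite-dimensional space $P$ of smooth sections of $\cE$ over $U_0$ such that, for $j\ge j_0(W)$, $n\ge0$ and every $C^j$ section $\sigma$ over $U_{-n}$,
\[
\inf_{p\in P}\|\sigma-p\|_{j,0}\lesssim e^{-Wn}\|\sigma\|_{j,-n}.
\]
\end{lemma}

\begin{proof}
Choose $k=j_0$ with $ck\ge2C+2W+4$, where $c,C$ are those of \eqref{eq-basic}. Let $J$ be the space of jets of order $k-1$ at $z$ of sections along the leaf. For $a\in J$, let $a_m$ be its Taylor polynomial in chart $-m$, and $|a|_m$ its norm in this chart. By \eqref{eq-basic},
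\begin{equation}\label{eq-tele}
\|a_{m+1}-a_m\|_{j,0}\lesssim e^{(C-ck)m}|a|_m .
\end{equation}
Oseledets' theorem gives $J=J'\oplus J''$, where the growth rates of $|\cdot|_m$ are at most $W+2$ on $J'$ and larger than $W+2$ on $J''$. For $a\in J'$, the sections $a_m$ converge in $C^\infty(U_0)$ to a section $a_\infty$, and
\[
\|a_n-a_\infty\|_{j,0}\lesssim e^{(C+W+3-ck)n}|a|_0 .
\]
We let $P$ be the space of these limits.

Suppose that $\|\sigma\|_{j,-n}=1$, and split the jet of $\sigma$ as $a'+a''$. Angles between Oseledets spaces decay subexponentially, so $|a'|_n,|a''|_n\lesssim e^{n/2}$. By \eqref{eq-basic} we get $\|\sigma-a'_n-a''_n\|_{j,0}\lesssim e^{-Wn}$ and $|a'|_0\lesssim e^{(C+1)n}$. The latter gives $\|a'_n-a'_\infty\|_{j,0}\lesssim e^{-Wn}$. Finally $|a''|_m\lesssim e^{n-(W+2)(n-m)}$ for $0\le m\le n$, and summing \eqref{eq-tele} from $0$ to $n-1$ gives $\|a''_n\|_{j,0}\lesssim e^{-Wn}$.
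\end{proof}

We call a measurable section or subbundle \emph{Lusin smooth} if, for every $j$ and $\varepsilon>0$, it agrees locally with a $C^j$ one outside a set of measure $\varepsilon$. It then has derivatives almost everywhere, in the approximate sense, and they are Lusin smooth. A semialgebraic map is analytic on each cell of a finite decomposition, so semialgebraic constructions preserve this class.

\begin{lemma}\label{lem-lusin}
Let $\sigma$ be an invariant measurable section of $\cE$. Suppose that, for all $j$ and $\varepsilon$, it agrees outside a subset of $SM$ of measure $\varepsilon$ with a section which is uniformly $C^j$ along unstable leaves. Then for almost every $z$, it agrees almost everywhere on $U_0$ with a smooth section.
\end{lemma}

\begin{proof}
Take $P$ and $j$ from Lemma~\ref{lem-finite} with $W=1$, and identify $U_0$ with a disc in the strong unstable leaf of $v$. Consider the points of $U_0$ which satisfy Birkhoff's theorem for $\phi_{-T}$ and for the exceptional sets with $\varepsilon=1/2,1/3,\dots$. They have full measure. If $\varepsilon<1/r$, any $r$ of them lie simultaneously outside the exceptional set at infinitely many times $-nT$. By Lemma~\ref{lem-finite}, the values of $\sigma$ at these $r$ points are a limit of values of elements of $P$, hence are the values of one element of $P$. Since $P$ is finite-dimensional, a single element works for all the points.
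\end{proof}

Smoothness on one leaf is enough to conclude.

\begin{lemma}\label{lem-oneleaf}
If $E^s$ is smooth along an open piece of one unstable leaf, then $M$ has constant curvature.
\end{lemma}

\begin{proof}
The projection $\pi$ onto $E^u$ along $E^s$ is an invariant $C^1$ section of $\mathrm{End}(T\cG)$, smooth along the given piece. The image of an unstable disc of $SM$ by $\phi_t$ becomes arbitrarily dense as $t$ grows. Hence every chart is crossed, near its unstable axis, by a $\Gamma$-translate of the piece, along which $\pi$ has $C^\infty$ bounds independent of the chart.

Let $z$ be arbitrary and take such a leaf in chart $-n$. In chart $0$ it is a graph $y=g(x)$ with $|g|\lesssim e^{-cn}$, and $x\mapsto\pi(x,g(x))$ has $C^j$ norm $\lesssim e^{Cn}$ by \eqref{eq-basic}. Lemma~\ref{lem-limit} shows that $E^s$ is uniformly smooth along all unstable leaves.

It is also uniformly smooth along stable leaves. By Journ\'e's lemma \cite{Jou88}, a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. So $E^s$ is $C^\infty$, and $E^u$ as well by symmetry. A geodesic flow in negative curvature with $C^\infty$ stable and unstable bundles is smoothly conjugate to that of a locally symmetric space \cite{BFL92}, and in dimension at least $3$ the two manifolds are then isometric \cite{BCG95}. A strictly $1/4$-pinched locally symmetric space has constant curvature.
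\end{proof}

\subsection{Relations}

Let $\cV\subset\cE$ be an invariant line subbundle. A \emph{relation} is a smooth section of $\cE^*$, over an open piece of an unstable leaf, which vanishes on $\cV$. Let $\cN_z\subset\cE_z^*$ be the space of values at $z$ of germs of relations. For a section $\sigma$ of $\cE^*$, we write $[\sigma]_n$ for the supremum over $U_n$ of the norm of $\sigma|_{\cV}$, read in chart $n$.

\begin{lemma}\label{lem-rel}
The following hold for almost every $z$.
\begin{enumerate}
\item Near $z$ on its unstable leaf, $\cN$ is a smooth subbundle, and the relations are its smooth sections.
\item Given $k$ and $W$, there are an integer $j$ and a finite measurable function $R$ on $SM$ with this property. For every $n\ge0$ and every smooth section $\sigma$ over $U_0$, there is a relation $\sigma'$ over $U_n$ such that
\[
\|\sigma-\sigma'\|_{k,n}\le R(\phi_{nT}v)\big([\sigma]_n+e^{-Wn}\|\sigma\|_{j,0}\big).
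\]
\item If $\sigma$ is smooth and $\sigma|_\cV$ vanishes to infinite order at $z$, then every finite jet of $\sigma$ at $z$ is the jet of a relation.
\end{enumerate}
\end{lemma}

\begin{proof}
The dimension of $\cN$ is almost everywhere equal to a constant $r$, and it is lower semicontinuous along unstable leaves. On a typical leaf it is therefore at most $r$ everywhere, and equal to $r$ near a typical point. This proves 1.

Let $P$ be given by Lemma~\ref{lem-finite} for $\cE^*$. The kernel of the seminorm $[\cdot]_0$ on $P$ consists of relations, and the distance to this kernel is at most a constant times $[\cdot]_0$. Applying this remark and Lemma~\ref{lem-finite} at the vector $\phi_{nT}v$ gives 2.

In the situation of 3, $[\sigma]_n$ decays faster than any exponential, and $R(\phi_{nT}v)$ is bounded along a subsequence. Passing from chart $n$ to chart $0$ multiplies the norm of a $k$-jet by at most $e^{C_kn}$, for some $C_k$. Taking $W>C_k$ in 2, we see that the $k$-jet of $\sigma$ is a limit of $k$-jets of relations. These form a linear subspace, which is closed.
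\end{proof}

\begin{proposition}\label{prop-transverse}
Suppose that $\cE$ is smooth on $\cG$, and that $\cV$ is continuous and uniformly smooth along stable leaves. Then $\cN$ is Lusin smooth.
\end{proposition}

We prove this by duality, with distributions carried by stable leaves. A \emph{layer} of order at most $k$, on an open piece of a stable leaf $\{x=0\}$, is a linear form on test sections $\psi$ of $\cE^*$ of the type
\[
\tau(\psi)=\sum_{|\alpha|\le k}\int\langle\partial_x^\alpha\psi(0,y),\tau_\alpha(y)\rangle\,dy,
\]
with smooth $\tau_\alpha$. This notion does not depend on the coordinates, and the \emph{symbol} $(\tau_\alpha)_{|\alpha|=k}$ transforms by pointwise invertible linear maps. Layers can be multiplied by smooth functions on $\cG$.

If $\sigma$ is a smooth section of $\cE^*$ over an unstable leaf $y=g(x)$, we can apply $\tau$ to the distribution $\sigma(x)\delta(y-g(x))$. The result is
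\[
\langle\tau,\sigma\rangle=\sum_\alpha\partial_x^\alpha\big\langle\sigma(x),\tau_\alpha(g(x))\big\rangle\Big|_{x=0}.
\]
When we change charts we keep this distribution fixed, so that the pairing is intrinsic. This multiplies $\sigma$ by a smooth positive Jacobian, which affects neither the property of being a relation nor the validity of \eqref{eq-basic}.

We call a layer \emph{admissible} if, at almost every point of its domain, it pairs to zero with all germs of relations. Admissible layers are stable under multiplication by smooth functions. The point is that there are enough of them to detect relations.

\begin{lemma}\label{lem-detect}
Let $z$ be typical, and let $\sigma$ be a smooth section over $U_0$ which pairs to zero with all germs at $z$ of admissible layers. Then $\sigma|_\cV$ vanishes to infinite order at $z$.
\end{lemma}

\begin{proof}
Fix $W$ and let $w\in U_{2n}\setminus U_{2n+2}$, with $n$ large. In chart $n$, the stable leaf of $w$ is a graph $x=f(y)$ with $|f|\lesssim e^{-cn}$. By interpolation, $\|f\|_{C^j}\lesssim e^{-cn/2}$ for all $j$. Let $e(y)$ be a unit section of $\cV$ along this graph. Still in chart $n$, put
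\[
m_r(\psi)=\int\langle\psi(rf(y),y),e(y)\rangle\,dy\qquad(0\le r\le1).
\]
The Taylor expansion of $m_r$ in $r$, truncated at order $k$ and evaluated at $r=1$, is the layer $\tau$ on $S_n$ with $\tau_\alpha=f^\alpha e/\alpha!$.

Let $\sigma'$ be a fixed germ of section along an unstable leaf, at a point of $S_0$. For large $n$ it is defined on a whole graph $y=g(x)$ across chart $n$, where its $C^j$ norms are $\lesssim e^{Cn}$. We have
\begin{equation}\label{eq-pair}
\langle m_r,\sigma'\rangle=\frac{\langle\sigma'(x),e(y)\rangle}{|\det(1-r\,Dg(x)Df(y))|},
\qquad\text{where } x=rf(y),\ y=g(x).
\end{equation}
The derivative of order $k+1$ in $r$ of this expression is $\lesssim\|f\|_{C^{k+2}}^{k+1}\|\sigma'\|_{C^{k+1}}$. We can therefore choose $k$, depending on $W$ but not on $\sigma'$, so that
\[
|\langle m_1-\tau,\sigma'\rangle|\lesssim e^{-Wn}.
\]

Consider the dual of the bundle of $k$-jets on $\cG$ of sections of $\cE^*$, tensored with the densities along stable leaves. Its sections along a stable leaf define layers, by integration by parts in $y$. The layer $\tau$ is defined by a section which is bounded in $C^\infty$ in chart $n$. The stable version of Lemma~\ref{lem-finite} gives a finite-dimensional space $P$ of layers on $S_0$, independent of $w$, and an element $p\in P$ which is $\lesssim e^{-Wn}$ close to $\tau$ in a $C^j$ norm with $j$ large. Thus, for each fixed $\sigma'$,
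\[
|\langle m_1-p,\sigma'\rangle|\lesssim e^{-Wn}.
\]

An element of $P$ which pairs to zero with all germs of relations is admissible, so it pairs to zero with $\sigma$. As a linear form on $P$, the section $\sigma$ is therefore a combination of finitely many germs of relations $\sigma_i$. By \eqref{eq-pair}, $\langle m_1,\sigma_i\rangle=0$. It follows that $|\langle m_1,\sigma\rangle|\lesssim e^{-Wn}$.

By \eqref{eq-pair} again, the norm of $\sigma|_\cV$ at $w$, read in chart $0$, is $\lesssim e^{(C-W)n}$. Since $\dist(w,z)\gtrsim e^{-Cn}$ and $W$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-transverse}]
Let $\Sigma_i(z)$ be the space of values at $z$ of symbols of admissible layers of order at most $i$. Its dimension is invariant and lower semicontinuous along stable leaves. As in Lemma~\ref{lem-rel}, each $\Sigma_i$ is a smooth bundle along the stable leaf near a typical point. By the definition of admissibility, $\cN\subset\Sigma_0^\perp$ almost everywhere.

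Fix $k$ and a typical $z$. For each $i\le k$, choose admissible layers of order $i$ whose symbols form a basis of $\Sigma_i$ near $z$. By induction on the order, every admissible layer of order at most $k$ near $z$ is a combination of these, with smooth functions of $y$ as coefficients.

Let $\theta_0(y)$ be a smooth section of $\Sigma_0^\perp$. Since the symbols are independent, we can solve degree by degree for smooth $\theta_\alpha(y)$, $1\le|\alpha|\le k$, so that
\begin{equation}\label{eq-solve}
\sum_\alpha\langle\theta_\alpha(y),\tau_\alpha(y)\rangle=0
\end{equation}
for the chosen layers, and hence for all admissible layers of order at most $k$. Put $\theta(x,y)=\sum\theta_\alpha(y)x^\alpha/\alpha!$. For such a layer $\tau$ and any test function $a$, we have $\tau(a\theta)=(a\tau)(\theta)=0$. So $\tau$ pairs to zero with the restriction of $\theta$ to any nearby unstable leaf.

Let $z'$ be a typical point of $S_0$ close to $z$, and use a chart centred at $z'$. Solving \eqref{eq-solve} at the single point $z'$ in all degrees larger than $k$, we prolong the $k$-jet of $\theta$ along the unstable leaf of $z'$ to a formal series which pairs to zero with all admissible layers. It is the Taylor series of a smooth section. By Lemmas~\ref{lem-detect} and~\ref{lem-rel}, the $k$-jet of $\theta$ along this leaf is the jet of a relation. In particular $\Sigma_0^\perp=\cN$ almost everywhere.

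When $\theta_0$ runs through a basis of $\Sigma_0^\perp$, the sections $\theta$ span a smooth subbundle $\cN'$ on a neighbourhood of $z$ in $\cG$. At almost every $z'\in S_0$ near $z$, it has contact of order $k$ with $\cN$ along the unstable leaf.

Let $Z_\rho$ be the set of points $w$ such that $\cN$ is smooth, with $C^{k+1}$ norm at most $1/\rho$, on the unstable ball of radius $\rho$ around $w$. Almost every $z$ is a density point of some $Z_\rho$. For almost every $w\in Z_\rho$ near $z$, we apply Taylor's formula along the unstable leaf of $w$, at the point $z'$ where it meets $S_0$. This gives
\[
\dist(\cN_w,\cN'_w)=O\big(\dist(w,z)^{k+1}\big).
\]
So $\cN$ has an approximate Taylor expansion of order $k$ at almost every point. By the theorem of Liu and Tai \cite{LT94}, a measurable map with this property agrees with a $C^k$ map outside a set of arbitrarily small measure.
\end{proof}

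\subsection{Invariant subbundles}

We now show that $E^s$ has no invariant subbundle of reasonable regularity, even after complexification, unless the curvature is constant. We first need the affine structure of the leaves.

\begin{lemma}\label{lem-affine}
Along the unstable leaf of $\xi$, the identification of $E^s$ with $T_\xi\partial X$ is uniformly Lipschitz in the charts. For $Y\in T_\xi\partial X$, the one-form $\omega(Y,\cdot)$ on this leaf is smooth and closed, and its $C^j$ norm in a chart is at most a constant times the norm of $Y$ in this chart.
\end{lemma}

\begin{proof}
In a chart, the unstable leaves solve a differential equation with $C^1$ coefficients, and $Y$ solves the linearised equation. This gives the first assertion.

Let $\sigma_n$ be the form with constant coefficients in chart $-n$ which equals $\omega(Y,\cdot)$ at $z$. The disc $U_0$ has diameter $\lesssim e^{-nT}$ in this chart. By (P2), the two forms differ by $\lesssim e^{(b-2)nT}|Y|$ on $U_0$, in chart $0$. Smoothness and the bounds follow from \eqref{eq-basic} and Lemma~\ref{lem-limit}. The exterior derivative along the leaves defines a continuous invariant tensor $E^s\to\Lambda^2(E^u)^*$, which vanishes by (P3).
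\end{proof}

Integrating these forms gives smooth local coordinates on the leaf, with values in $T^*_\xi\partial X$. We call them \emph{affine coordinates}.

\begin{lemma}\label{lem-sub}
Let $\cJ(z)$ be an invariant, finite, nonempty family of proper nonzero complex subspaces of $E^s_z\otimes\CC$, defined almost everywhere. Suppose that it is Lipschitz, for the Hausdorff distance, on subsets of $SM$ of measure arbitrarily close to $1$. Then $M$ has constant curvature.
\end{lemma}

\begin{proof}
Two typical vectors on the same strong unstable leaf lie in one such subset at arbitrarily large negative times $-t$. Their two families, seen in $T_\xi\partial X\otimes\CC$, are then $O(e^{-t})$ apart for the norm at time $-t$. By (P2), they are $O(e^{(b-2)t})$ apart for the norm at time $0$. So $\cJ(\xi,\eta)$ depends almost everywhere only on $\xi$. In the same way, the family of its $\omega$-annihilators in $E^u\otimes\CC$ depends only on $\eta$.

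Freezing a typical $\eta$, we see that $\cJ$ agrees almost everywhere with a finite union of continuous subbundles over $\partial X\setminus\{\eta\}$. Two such sets have connected intersection, because $d\ge2$, so these subbundles extend to $\partial X$. We obtain continuous proper nonzero subbundles $F,F'$ of $T\partial X\otimes\CC$ such that $F'_\eta$ is the annihilator of $F_\xi$ for all $\xi\ne\eta$. In particular, $F\cap\overline F$ and $F'\cap\overline{F'}$ have constant rank.

We claim that there are no nonzero continuous real subbundles $F_1,F_2$ of $T\partial X$ with $\omega(F_{1,\xi},F_{2,\eta})=0$ for all $\xi\neq\eta$. Otherwise, Peano's theorem gives piecewise $C^1$ curves $c_1,c_2:\R\to\partial X$ of unit speed, tangent to $F_1$ and $F_2$, with $c_1(0)=c_2(0)$. The function
\[
\Phi(s,t)=e^{-(c_1(s)|c_2(t))}
\]
is continuous, and vanishes exactly when $c_1(s)=c_2(t)$. Choose a point where $\Phi>0$, and take the largest open square centred there on which $\Phi>0$. By \eqref{eq-area}, $\Phi$ is the product of a function of $s$ and a function of $t$ on the closed square. It vanishes at some point of the closed square, hence on a whole segment parallel to an axis. So one of the curves is constant on an interval, a contradiction.

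The claim gives $F\cap\overline F=0$ and $F'\cap\overline{F'}=0$. Since $F$ and $F'$ have complementary dimensions, they define complex structures on $E^s$ and $E^u$. The structure on $E^u$ is constant in the affine coordinates of each unstable leaf, because $F'_\eta$ is the annihilator of $F_\xi$. It is preserved by stable holonomies, because it depends only on $\eta$. These holonomies are therefore holomorphic in affine coordinates, and Cauchy's estimates make them smooth with locally uniform bounds. The same holds for unstable holonomies.

The product map from $U_0\times S_0$ to $\cG$ is thus, near $z$, a $C^1$ diffeomorphism which is uniformly smooth in each variable. It is smooth by Journ\'e's lemma. Hence $E^s$ is smooth, and Lemma~\ref{lem-oneleaf} applies.
\end{proof}

We can now finish the algebraic case. The \emph{prolongation} $\fh^{(1)}$ of a linear Lie algebra $\fh\subset\mathfrak{gl}(V)$ is the space of linear maps $a:V\to\fh$ such that $a(u)u'=a(u')u$. We use one consequence of the classification of Cartan and Kobayashi--Nagano \cite{KN65}: an irreducible complex linear Lie algebra with nonzero prolongation either contains the identity, or is $\mathfrak{sl}(V)$ or $\fsp(V)$.

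\begin{proof}[Proof of Theorem~\ref{th-alg}]
Put $\cE=\Sym^m(\Lambda^dT\cG)$ and $\cV=(\Lambda^dE^s)^m$. The constant $1$ and the entries of $A$ are Pl\"ucker coordinates of $E^s$. So in the algebraic case we can choose $m$ such that, almost everywhere, $\cN_z$ contains a polynomial which does not vanish on all Lagrangian subspaces. By Proposition~\ref{prop-transverse}, $\cN$ is Lusin smooth.

Let $\fh_z\subset\fsp(T_z\cG)$ be the stabiliser of $\cN_z$. It is a proper subalgebra, because the elements of $\cN_z$ vanish at $E^s_z$ and the symplectic group is transitive on Lagrangian subspaces. An invariant measurable subbundle is the sum of its intersections with the Oseledets spaces. Hence $\fh_z$ contains the endomorphism which acts on each Oseledets space of $T_z\cG$ by its exponent. In particular, every $\fh_z$-submodule of $T_z\cG$, or of its complexification, is the sum of its stable and unstable parts.

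By ergodicity, one of the three following situations holds almost everywhere.

\paragraph{Assume the action of $\fh$ is not completely reducible.}
The sum $E$ of the irreducible submodules is a proper nonzero invariant subbundle of $T\cG$. It is a semialgebraic function of $\cN$, so it is Lusin smooth. If its stable part is a proper nonzero subbundle of $E^s$, Lemma~\ref{lem-sub} applies, and likewise for its unstable part. Otherwise $E$ is $E^s$ or $E^u$, say $E^s$ by symmetry. Then the projection onto $E^u$ along $E^s$ satisfies the hypothesis of Lemma~\ref{lem-lusin}, and we conclude by Lemma~\ref{lem-oneleaf}.

\paragraph{Assume it is completely reducible and $\fh^{(1)}\ne0$.}
Complexify, and write $T_z\cG\otimes\CC=\bigoplus V_i$ with $V_i$ irreducible. Let $\fh_i$ be the ideal which acts trivially on all the summands other than $V_i$. For $a\in\fh^{(1)}$, $u\in V_i$ and $u'\in V_j$ with $j\ne i$, the vector $a(u)u'=a(u')u$ lies in $V_i\cap V_j=0$. So $\fh_i^{(1)}\neq0$ for some $i$.

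As a module over the ideal $\fh_i$, the space $V_i$ is a sum of isomorphic irreducible modules, and the same argument shows that there is only one of them. The $\omega$-orthogonal of $V_i=\fh_i\cdot(T_z\cG\otimes\CC)$ is the space killed by $\fh_i$, so $V_i$ is symplectic. By the classification, $\fh_i=\fsp(V_i)$. Since $\fh$ is proper, $V_i$ is a proper subspace.

Only finitely many nonzero symplectic subspaces $V$ are such that $\fsp(V)$ is an ideal of $\fh\otimes\CC$. They form an invariant family which depends semialgebraically on $\cN$. The stable part of $V$ has half its dimension, so Lemma~\ref{lem-sub} applies to the family of these stable parts.

\paragraph{Assume $\fh^{(1)}=0$.}
The orbits of the symplectic group on a Grassmannian are locally closed. By ergodicity, $\cN_z$ belongs almost everywhere to a single orbit, so there are local Lusin smooth symplectic frames in which $\cN$ is constant. At almost every point, the connections on $T\cG$ which preserve $\omega$ and $\cN$ therefore form a nonempty affine space, directed by $T^*\cG\otimes\fh$.

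Their torsion, taken modulo the image of $T^*\cG\otimes\fh$, is invariant and vanishes by (P3). Since $\fh^{(1)}=0$, exactly one of them is torsion-free. This connection $\nabla$ is invariant and Lusin smooth. It is a section of the smooth bundle $\mathrm{Hom}(J^1T\cG,T^*\cG\otimes T\cG)$, so by Lemma~\ref{lem-lusin} it has a smooth version along $U_0$ for almost every $z$.

The covariant derivative of the $C^1$ subbundle $E^s$ is an invariant section of $T^*\cG\otimes\mathrm{Hom}(E^s,T\cG/E^s)$. It vanishes almost everywhere by (P3). Along a typical $U_0$, the bundle $E^s$ is thus parallel for a smooth connection. Hence it is smooth there, and Lemma~\ref{lem-oneleaf} ends the proof.
\end{proof}

\section{Transcendental case}

We first turn the equivalence of two measures into an identity between their kernels. We then prove Theorem~\ref{th-upper}, and finally show that in the transcendental case the identity contradicts it.

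\subsection{Currents and kernels}

Work in chart $0$ at a point $z$. Let $\eta_s$ be the endpoint of the stable leaf $x=f_s(y)$ and $\xi_t$ that of the unstable leaf $y=g_t(x)$, and let $(x,y)$ be the intersection of these two leaves. Put
\[
J_s(y)=\det\partial_sf_s(y),\qquad J'_t(x)=\det\partial_tg_t(x).
\]
These functions equal $1$ at $y=0$ and at $x=0$. By Lemma~\ref{lem-affine} and its symmetric statement, they are uniformly smooth in $y$ and in $x$ respectively. Differentiating the equations of the two leaves gives $dx\,dy=H_\lambda\,ds\,dt$, where
\begin{equation}\label{eq-Hl}
H_\lambda(s,t)=\frac{J_s(y)\,J'_t(x)}{\det\big(1-Df_s(y)Dg_t(x)\big)}.
\end{equation}

The leaves are Lagrangian, so $f_s=\nabla F_s$ and $g_t=\nabla F'_t$ with $F_s(0)=F'_t(0)=0$. The integral of $x\cdot dy$ around the quadrilateral formed by the two leaves and the two axes is $F_s(y)+F'_t(x)-x\cdot y$. By \eqref{eq-area}, the function $e^{2h(\xi_t|\eta_s)}$ equals, up to positive continuous factors depending on one variable,
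\begin{equation}\label{eq-Hm}
H_\mu(s,t)=\exp\big(\pm h\,(F_s(y)+F'_t(x)-x\cdot y)\big).
\end{equation}
The sign will not matter.

We recall some potential theory \cite{AS85,Anc87,Kai90}. The Martin kernel $K_\eta(x)=\lim_{y\to\eta}G(x,y)/G(o,y)$ is positive and harmonic, and $d\nu_x=K_\eta(x)\,d\nu(\eta)$. The Na\"im kernel is positive and continuous off the diagonal, one has $\Theta(\xi,\eta)=\lim_{x\to\xi}K_\eta(x)/G(x,o)$, and the current $\Theta\,d\nu\,d\nu$ is $\Gamma$-invariant. Ancona's inequality gives
\begin{equation}\label{eq-ancona}
K_\eta(x)\le C_R\,G(x,x')\,K_\eta(x')
\end{equation}
when $x'$ is within distance $R$ of the ray from $x$ to $\eta$, and $\dist(x,x')\ge1$.

The proof of the next lemma follows \cite[\S3.2]{Glo15}.

\begin{lemma}\label{lem-kernel}
Suppose that $\nu$ is equivalent to $\lambda$ or to $\mu$, and let $H$ be $H_\lambda$ or $H_\mu$ accordingly. There are positive continuous functions $p,q$ such that
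\[
\Theta(\xi_t,\eta_s)=p(s)\,q(t)\,H(s,t)
\]
for all small $s$ and $t$.
\end{lemma}

\begin{proof}
The volume of $\cG$ and the Bowen--Margulis current $e^{2h(\xi|\eta)}d\mu\,d\mu$ are invariant and ergodic. The invariant current $\Theta\,d\nu\,d\nu$ is equivalent to one of them, hence proportional to it. In the chart, the latter is $H$ times a product measure of full support. So the identity holds almost everywhere for this product measure, with measurable positive $p$ and $q$. Freezing a typical $t$ shows that $p$ agrees almost everywhere with a positive continuous function, and similarly for $q$. By continuity the identity then holds everywhere.
\end{proof}

\subsection{Harmonic functions on half-spaces}

The idea of the proof of Theorem~\ref{th-upper} is to cut $X$ into thin slabs orthogonal to $\gamma$. Few harmonic functions can cross a slab without losing a definite part of their norm.

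\begin{proof}[Proof of Theorem~\ref{th-upper}]
For $x\in X$, let $\gamma(p(x))$ be the nearest point of $\gamma$ and $r(x)$ the distance to it. By comparison, $|\nabla p|\le1/\cosh r$, and the volume element in Fermi coordinates $(p,r,\vartheta)$ is at most $Ce^{bdr}\,dp\,dr\,d\vartheta$. Put
\[
\Omega_a=\{p<a\},\qquad Q_a(u)=\int_{\Omega_a}u^2 .
\]
The bottom of the spectrum of $X$ is at least $d^2/4$ \cite{McK70}. Hence $G(\cdot,x')$ is square integrable outside the unit ball around $x'$, uniformly in $x'$. Using \eqref{eq-ancona} with $x'=\gamma(L/2+1)$ and Harnack's inequality, we get
\begin{equation}\label{eq-top}
Q_{L/2}(K_{\eta_j})\le e^{CL}.
\end{equation}
From now on we regard $Q_a$, for $a\le L/2$, as a quadratic form on $\R^N$, through the linear combinations $u$ of the functions $K_{\eta_j}$.

\paragraph{Boundary values are controlled by $Q_1$.}
By the mean value inequality, $|u|\le CQ_1(u)^{1/2}$ on $\overline{\Omega_0}$, and $u$ tends to zero at infinity in this set. Let $\xi_0=\gamma(-\infty)$ and $Z=\{\zeta\in\partial X:(\zeta|\xi_0)\le R\}$. Seen from a point $x\in\partial\Omega_0$, every point of $\partial X\setminus Z$ has Gromov product at least $R-C$ with $\xi_0$. Harmonic measures have no atoms and $M$ is compact, so we can fix $R$ such that $\nu_x(Z)\ge1/2$ on $\partial\Omega_0$. The maximum principle gives
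\[
|u(x)|\le CQ_1(u)^{1/2}\,\nu_x(Z)\qquad(x\in\Omega_0).
\]
For $x$ close to $\xi_0$, the rays from $x$ to $Z$ pass at bounded distance from $o$, and $\nu_x(Z)\le CG(x,o)$ by \eqref{eq-ancona}. So for $\xi$ in a neighbourhood $O$ of $\xi_0$, the linear form $u\mapsto\lim_{x\to\xi}u(x)/G(x,o)$ is bounded by $CQ_1^{1/2}$. Hadamard's inequality gives
\begin{equation}\label{eq-bottom}
|\det\Theta(\xi_i,\eta_j)|\le C^N(\det Q_1)^{1/2}.
\end{equation}
In particular we may assume that $Q_1$ is positive definite.

\paragraph{Crossing one slab.}
Let $0<\delta\le1$ and $1\le a\le L/2-\delta$. Let $u_1,\dots,u_N$ be orthonormal for $Q_{a+\delta}$, and let $\rho$ be the distance to the complement of $\Omega_{a+\delta}$. We bound $\sum_iQ_a(u_i)$.

For a harmonic function $u$ and a compactly supported Lipschitz function $\chi$, one has $\int|\nabla(\chi u)|^2=\int|\nabla\chi|^2u^2$. Hence $\frac{d^2}4\int\chi^2u^2\le\int|\nabla\chi|^2u^2$. Since $u_i\in L^2(\Omega_{a+\delta})$, this inequality extends by truncation to $\chi=\min(1,\rho/4)$, and gives
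\[
\sum_i\int_{\{\rho\ge4\}}u_i^2\le\frac N4 .
\]

Where $\rho<4$, we apply the mean value inequality to all unit combinations of the $u_i$, and obtain $\sum_iu_i^2\le C\rho^{-d-1}$. On $\Omega_a\cap\{\rho<4\}$, the quantity $w=a+\delta-p$ satisfies $\delta\le w\le C\rho e^{-r}$, by the bound on $\nabla p$. The contribution of this region is therefore at most
\[
C\int_0^{\log(C/\delta)}\!\!\int_\delta^\infty(we^r)^{-d-1}e^{bdr}\,dw\,dr
\le C\delta^{-d}\int_0^{\log(C/\delta)}e^{(bd-d-1)r}\,dr\le C_0\delta^{-D}.
\]

\paragraph{Conclusion.}
Take $\delta=(4C_0/N)^{1/D}$. The trace of $Q_a$ with respect to $Q_{a+\delta}$ is then at most $N/2$, so $\det Q_a\le2^{-N}\det Q_{a+\delta}$ by the inequality of means. There are $\lfloor(L/2-1)/\delta\rfloor$ slabs between $1$ and $L/2$, and $\det Q_{L/2}\le e^{CLN}$ by \eqref{eq-top}. Together with \eqref{eq-bottom}, this proves the theorem.
\end{proof}

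\subsection{Determinant comparison}

It remains to bound the determinants of $H_\lambda$ and $H_\mu$ from below. We will treat the slopes $A$ and $B$ as independent variables, which reduces the question to two explicit polynomial kernels. The \emph{rank} of a polynomial in $(A,B)$ is the rank of its matrix of coefficients. It is also the dimension of the space of polynomials in $A$ spanned as $B$ varies.

\begin{lemma}\label{lem-rank}
On pairs of symmetric $d\times d$ matrices, the polynomials $\tr\Sym^k(AB)$ and $\tr\big((AB)^k\big)$ both have rank at least $\binom{k+2d-2}{2d-2}$.
\end{lemma}

\begin{proof}
We may work over $\CC$ and assume $k\ge1$. Suppose first that $d=2$. The determinant is a nondegenerate quadratic form on the three-dimensional space of symmetric matrices. Let $\vartheta$ be the angle, for this form, between $A$ and the adjugate of $B$. The eigenvalues of $AB$ are $\sqrt{\det A\det B}\,e^{\pm i\vartheta}$. Up to nonzero constants, the two polynomials are therefore
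\[
(\det A\det B)^{k/2}\,\kappa^{-1}C_k^\kappa(\cos\vartheta)
\]
for $\kappa=1$ and for $\kappa\to0$, where $C_k^\kappa$ is the Gegenbauer polynomial. Its expansion in Legendre polynomials is \cite[\S7.1]{AAR99}
\[
C^\kappa_k=\sum_{0\le i\le k/2}(2k-4i+1)\frac{(\kappa)_{k-i}\,(\kappa-\frac12)_i}{(\frac32)_{k-i}\;i!}\,P_{k-2i}.
\]
After division by $\kappa$, no coefficient vanishes in either case. By the addition theorem for spherical harmonics, the term of index $i$ is a nondegenerate kernel on the space of harmonic polynomials of degree $k-2i$ multiplied by $\det^i$. The direct sum of these spaces is the space of all homogeneous polynomials of degree $k$ in $A$. So all of them are spanned as $B$ varies.

For general $d$, take two independent vectors $x,y$ and let $B$ vary in the symmetric square of their plane. By the case $d=2$, the span contains the polynomial $A\mapsto(x^{\top}Ay)^k$. As $x$ and $y$ vary, these polynomials span a space whose dimension is that of the space of degree $k$ forms in the quantities $x_iy_j+x_jy_i$. The $2d-1$ quantities with $i=1$ or $i=j$ are algebraically independent, which gives the bound.
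\end{proof}

We call \emph{stable variables} the coordinates of $s$, the entries of $A(s)$, the higher Taylor coefficients of $f_s$ at $y=0$, and the Taylor coefficients of positive order of $J_s$ at $y=0$. They are bounded continuous functions on $U_0$. The \emph{unstable variables} are defined in the same way from $t$, $g_t$ and $J'_t$.

The next lemma is the only place where transcendence is used. It says that the coefficient of a monomial in $s$ and $A$ can be extracted by a measure supported very close to $z$, at a cost governed by the degree of this monomial.

\begin{lemma}\label{lem-extract}
Assume the transcendental case. There is a constant $C_1$, depending only on $M$ and $T$, with the following property. Let $\iota\in\{0,1\}$, $k\ge1$ and $W>0$, and fix a finite list of monomials $\mathsf q$ in the stable variables. For almost every $z$, there is a set of integers $n$ of density larger than $1/2$ such that, for each monomial $\mathsf m=s^\alpha A^\gamma$ with $|\alpha|=\iota$ and $|\gamma|\le k$, some signed measure $\varpi_{\mathsf m}$ on $\overline{U_n}$ satisfies:
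\begin{enumerate}
\item $\|\varpi_{\mathsf m}\|\lesssim e^{C_1kn}$;
\item $\big|\int\mathsf m\,d\varpi_{\mathsf m}-1\big|\lesssim e^{-Wn}$;
\item $\big|\int\mathsf q\,d\varpi_{\mathsf m}\big|\lesssim e^{-Wn}$ for each $\mathsf q\ne\mathsf m$ in the list which involves only $s$ and $A$, or has degree larger than $\iota$ in $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give weight $i$ to the Taylor coefficients of order $i\ge1$ of a graph $x=f(y)$ with symmetric slope, and to those of a density $J(y)$ with $J(0)=1$. Let $\cP$ be the space of polynomials of weight at most $l$ in these coefficients, with $l$ large enough to contain all the monomials concerned.

These spaces form a bundle. Indeed, in a change of chart which preserves the unstable leaf, the new coordinate $y'$ and its derivative $\partial_xy'$ vanish on $\{y=0\}$. So the linear part of $y\mapsto y'(f(y),y)$ depends only on $s=f(0)$. By inversion of series, each new coefficient of order $i$ is a polynomial of weight at most $i$ in the old ones, depending smoothly on $s$. The polynomials in $A$ alone form an invariant subbundle $\cQ$.

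Evaluation at $(f_s,J_s)$ is an invariant section $e$ of $\cP^*$. We apply Lemma~\ref{lem-rel} to the line $\cV=\R e$, and obtain $\cN\subset\cP$. A monomial in the stable variables is a function $\langle\sigma,e\rangle$, where $\sigma$ is a smooth section of $\cP$ over $U_0$.

We claim that $\cN\cap\cQ=0$ almost everywhere. The dimension of this intersection is almost everywhere constant. Near a typical $z$ on its unstable leaf it is also upper semicontinuous, so it is constant there, and $\cN\cap\cQ$ is a smooth subbundle. A section of it which does not vanish at $z$ would be a polynomial as in Definition~\ref{def-alg}. This proves the claim.

Consequently, the $\iota$-jets at $z$ of relations meet the $\iota$-jets of sections of $\cQ$ only in zero. Every linear form on the latter thus extends to a linear form on the $\iota$-jets of sections of $\cP$ which kills the relations.

Consider the linear form which reads the coefficient of $\mathsf m$ in chart $0$. The variables $(s,A)$ of chart $n$ are functions of those of chart $0$ which vanish at the origin and are affine in $A$. Their coefficients have one-jets at $s=0$ of size $\lesssim e^{Cn}$, where $C$ depends only on $M$ and $T$. Only monomials of degree at most $k+1$ in these variables contribute to the coefficient of $\mathsf m$. So our linear form has norm $\lesssim e^{C(k+1)n}$ in chart $n$.

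An equivariant surjection of bundles maps each Oseledets space onto the Oseledets space with the same exponent. We can therefore choose the extension $u$ with norm $|u|_n\lesssim e^{C_1kn}$ in chart $n$, where $C_1=2C+1$ does not depend on $l$.

Now apply Lemma~\ref{lem-rel}.2 with $W+C_1k$ in place of $W$. By Birkhoff's theorem, $R(\phi_{nT}v)$ is bounded on a set of integers $n$ of density larger than $1/2$. For these $n$ and all smooth $\sigma$,
\[
|u(\sigma)|\lesssim e^{C_1kn}\sup_{U_n}|\langle\sigma,e\rangle|+e^{-Wn}\|\sigma\|_{j,0}.
\]
By the Hahn--Banach and Riesz theorems, there is a measure $\varpi_{\mathsf m}$ on $\overline{U_n}$ which satisfies 1 and
\[
\Big|u(\sigma)-\int\langle\sigma,e\rangle\,d\varpi_{\mathsf m}\Big|\lesssim e^{-Wn}\|\sigma\|_{j,0}.
\]
This gives 2 and 3, since a monomial of degree larger than $\iota$ in $s$ has zero $\iota$-jet.
\end{proof}

\begin{proposition}\label{prop-lower}
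Assume the transcendental case, and let $H$ be $H_\lambda$ or $H_\mu$. For every $k\ge1$ there is an integer $N\ge\frac1d\binom{k+2d-1}{2d-1}$ such that, for almost every $z$ and infinitely many $n$,
\[
\sup\big\{|\det(H(s_i,t_j))_{1\le i,j\le N}|\ :\ s_i\in U_n,\ t_j\in S_{-n}\big\}\gtrsim e^{-2C_1kNn}.
\]
\end{proposition}

\begin{proof}
On $U_n\times S_{-n}$, the quantities $s$, $t$, $A$ and $B$ are $\lesssim e^{-cn}$ in chart $0$. We solve $x=f_s(y)$, $y=g_t(x)$ by iteration, replacing $f_s$ and $g_t$ by Taylor polynomials, and substitute in \eqref{eq-Hl} or \eqref{eq-Hm}. Each step gains a factor $e^{-cn}$. So, for any $W$, the function $H$ agrees up to an error $\lesssim e^{-Wn}$ with a polynomial in the stable and unstable variables which does not depend on $n$. This polynomial is a truncation of a formal series in $s,t,A,B$, whose first terms in $(s,t)$ we now compute.

For $H_\lambda$, put $\iota=0$. The formal solution $(x,y)$ vanishes when $s=t=0$. So the part of $H_\lambda$ of degree zero in $s$ and in $t$ is
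\[
\det(1-AB)^{-1}=\sum_{i\ge0}\tr\Sym^i(AB).
\]

For $H_\mu$, put $\iota=1$. To first order in $(s,t)$,
\[
x=(1-AB)^{-1}(s+At),\qquad y=(1-BA)^{-1}(t+Bs).
\]
To second order, $F_s(y)+F'_t(x)-x\cdot y=\frac12(s\cdot y+t\cdot x)$. So the part of $H_\mu$ of degree at most one in $s$ and at most one in $t$ is
\[
1\pm h\,s^{\top}(1-BA)^{-1}t .
\]
The sum of the $d$ diagonal entries of $(1-BA)^{-1}$ is $\sum_i\tr((AB)^i)$.

In both cases, this leading part involves only $s,t,A,B$. Consider the matrix of its coefficients on the monomials of degree exactly $\iota$ in $s$ and in $t$, and of degree at most $k$ in $A$ and in $B$. By Lemma~\ref{lem-rank}, its rank $N$ satisfies
\[
N\ge\frac1d\sum_{i\le k}\binom{i+2d-2}{2d-2}=\frac1d\binom{k+2d-1}{2d-1}.
\]
Choose monomials $\mathsf m_1,\dots,\mathsf m_N$ in $(s,A)$ and $\mathsf m'_1,\dots,\mathsf m'_N$ in $(t,B)$ which index an invertible submatrix.

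Take $W>2C_1k$, and truncate the series far enough for the error to be $\lesssim e^{-Wn}$ and for these monomials to be kept. Apply Lemma~\ref{lem-extract} and its symmetric statement to all the monomials of the truncation. Two sets of density larger than $1/2$ have infinite intersection. So for infinitely many $n$ we have measures $\varpi_i$ on $\overline{U_n}$ and $\varpi'_j$ on $\overline{S_{-n}}$, attached to $\mathsf m_i$ and $\mathsf m'_j$.

Every term of the truncation outside the leading part has degree larger than $\iota$ in $s$ or in $t$. Hence $\iint H\,d\varpi_i\,d\varpi'_j$ differs from the coefficient of $\mathsf m_i\mathsf m'_j$ by $\lesssim e^{(2C_1k-W)n}$. The determinant of these integrals therefore tends to a nonzero number. By multilinearity it equals
\[
\int\det\big(H(s_i,t_j)\big)\prod_id\varpi_i(s_i)\prod_jd\varpi'_j(t_j),
\]
and the product measure has total variation $\lesssim e^{2C_1kNn}$.
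\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
The curvature is not constant, so by Theorem~\ref{th-alg} we are in the transcendental case. Suppose that $\nu$ is not singular with respect to $\lambda$, or not singular with respect to $\mu$. By ergodicity it is equivalent to this measure. Since $d\ge2$ and $b<2$, we can choose $D$ with
\[
\max(d,bd-1)<D<2d-1 .
\]

Take a typical vector $v$, let $o$ be its base point and $\gamma$ its geodesic. For large $n$, the points $\xi_t$ with $t\in S_{-n}$ belong to the neighbourhood $O$ of Theorem~\ref{th-upper}. The points $\eta_s$ with $s\in U_n$ satisfy $(\eta_s|\gamma(+\infty))\ge nT-C$. By Lemma~\ref{lem-kernel}, the $N\times N$ determinants of $\Theta$ and of $H$ at these points agree up to factors which are bounded above and below independently of $n$.

We compare Theorem~\ref{th-upper} with Proposition~\ref{prop-lower} and let $n$ tend to infinity. This gives
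\[
T\,(cN^{1/D}-C)\le2C_1k,
\]
with constants independent of $k$. So $N=O(k^D)$, which contradicts $N\ge\frac1d\binom{k+2d-1}{2d-1}$ when $k$ is large.
\end{proof}

\subsubsection{A remark on the pinching}

We have not proved the two conjectures for arbitrary negative curvature. The inequality $b<2$ is used for two separate purposes. It gives the properties (P1)--(P3) and the holonomy invariance of Lemma~\ref{lem-sub}, on which Theorem~\ref{th-alg} rests. It also gives $bd-1<2d-1$ in the last proof. Theorem~\ref{th-upper} itself holds for every $b$, but when $b\ge2$ it no longer contradicts the lower bound.

\end{document}
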